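\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathrm{M}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\mathop{\mathrm{Tr}}}
\newcommand{\ntr}{\mathop{\mathrm{tr}}}
\newcommand{\rn}[1]{\|#1\|_{\mathrm{r}}}

\begin{document}

\title{Intrinsic freeness with large matrix coefficients}
\author{Claude}
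\date{Autonomous unpublished manuscript}

\begin{abstract}
The spectrum of a nonhomogeneous random matrix is close to that of a model from free probability when a certain covariance parameter $v$ is small. This parameter deteriorates rapidly under tensor products. We show that the phenomenon it detects is far more stable. Consider $d\times d$ random matrices that are either jointly Gaussian, with arbitrary mean and covariance, or sums of independent random matrices. We prove that a noncommutative polynomial of these matrices with arbitrary $D\times D$ coefficients has no outliers from its free model as soon as $v(\log d)^{1/2}+v(\log D)^{1/4}$ is small. Both exponents are optimal. The range $\log D\ll v^{-4}$ lies well beyond the range $\log D\ll v^{-2}$ to which trace methods are confined. The result applies to sparse matrices and to matrices with dependent entries, and determines the exact threshold for random band matrices. The proof has two parts: a dimension-free de Finetti theorem for Jucys--Murphy elements yields a Khintchine inequality, and a $C^*$-algebraic argument upgrades this inequality to a sharp bound on the whole spectrum.
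\end{abstract}

\maketitle

\section{Introduction}

Many random matrices that arise in operator algebras and quantum information are assembled from two ingredients: a small number of random matrices, and deterministic coefficients that act on a separate tensor factor. The coefficients are usually not under our control, and their dimension may be much larger than that of the random matrices. One would like to describe the spectrum of such a model for every choice of coefficients.

Free probability provides such a description for a very general class of random matrices, provided the coefficients are not too large. Some restriction is necessary, because large enough coefficients can store a list of all possible outcomes of the random matrices. The aim of this paper is to determine how large the coefficients may be, without assuming symmetry, homogeneity, or independence of the entries.

\subsection{Intrinsic freeness}

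A self-adjoint $d\times d$ random matrix with centered jointly Gaussian entries can be written as $H=\sum_i g_iB_i$, where $g_i$ are i.i.d.\ standard Gaussians. Its free model is $H_\fr=\sum_i B_i\otimes s_i$, where $(s_i)$ is a free semicircular family. Define
\begin{equation}\label{eq:par}
\sigma(H)^2=\Big\|\sum_i B_i^2\Big\|,\qquad
v(H)=\sup_{\|x\|\le1}\Big\|\sum_i x_iB_i\Big\|_\HS .
\end{equation}
Thus $v(H)^2$ is the norm of the covariance matrix of the entries. Bandeira, Boedihardjo and van Handel \cite{BBvH} discovered that the spectrum of $H$ lies close to that of $H_\fr$ when $v(H)(\log d)^{3/2}\ll\sigma(H)$. They called this phenomenon \emph{intrinsic freeness}, and used it to extend the strong asymptotic freeness theorem of Haagerup and Thorbj{\o}rnsen \cite{HT05} to sparse matrices and to matrices with dependent entries. The theory was extended to sums of independent random matrices in \cite{BvH24}.

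\subsection{Matrix coefficients}\label{sec:history}

Let $H_1,\ldots,H_r$ be jointly Gaussian matrices as above, with $\sigma(H_l)\le1$ and $v(H_l)\le v$. Given self-adjoint contractions $A_l\in\M_D(\C)$, consider
\begin{equation}\label{eq:pencil}
X=\sum_{l=1}^r A_l\otimes H_l .
\end{equation}
The parameter $v(X)$ can be as large as $v\sqrt D$. The bounds of \cite{BBvH} are therefore informative only for $D\ll v^{-2}$, up to logarithmic factors; this limitation is discussed at length in \cite[\S8.1]{BBvH}. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} recently introduced a parameter that is better behaved under tensor products. Their inequality gives $\EE\|X\|\le2\sigma(X)+O(v\sqrt{\log(dD)})$ for fixed $r$, which is useful when $\log D\ll v^{-2}$.

The question has a longer history for the classical invariant ensembles of dimension $N$, for which $v^2\asymp1/N$. Pisier \cite{Pis14} bounded the norm up to a factor $2$ when $\log D=o(N)$. Motivated in part by the work of Hayes \cite{Hay22}, the sharp asymptotics were established for increasingly large $D$ in \cite{CGP22,BC22,BC23,MdlS,Par24}, until Chen, Garza-Vargas and van Handel \cite{CGvH} reached the full range $\log D=o(N)$. On the other hand, the free prediction can fail when $\log D\asymp N^2$. What happens in between is a question of Pisier; see \cite[\S1.3.1]{CGvH}.

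None of these results goes beyond $\log D\asymp v^{-2}$, and there is a structural reason for this \cite[\S1.3.1]{CGvH}. The matrix $H$ may have an outlier with probability $e^{-C/v^2}$, and this outlier is repeated $D$ times in the spectrum of $\id_D\otimes H$. When $\log D\gg v^{-2}$, the expected number of outliers is therefore large even in a trivial example. No argument that bounds the norm by an expected trace can succeed in this regime.

\subsection{Overview of main results}

Our main result is that intrinsic freeness persists up to $\log D\ll v^{-4}$. We begin with a special case.

\begin{thm}\label{thm:intro}
For every $\varepsilon>0$ and $r\in\mathbb N$ there is $c>0$ such that the model \eqref{eq:pencil} satisfies
$$
\PP\big[\|X\|\le\|X_\fr\|+\varepsilon\big]\ge1-e^{-c/v^2}
\quad\text{whenever}\quad
v(\log d)^{\frac12}+v(\log D)^{\frac14}\le c .
$$
\end{thm}

The dimension of the random matrices and that of the coefficients enter with different exponents, and neither exponent can be improved. The full statement, Theorem \ref{thm:main}, is more general in three respects:
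\begin{enumerate}[$\bullet$]
\item it applies to arbitrary noncommutative polynomials, in which deterministic $d\times d$ matrices may also appear;
\item it controls the entire spectrum, including its gaps;
\item it applies to sums of independent random matrices as well as to Gaussian matrices.
\end{enumerate}
In some models the condition on $D$ is also necessary.

\begin{thm}\label{thm:band}
For each $N$, let $H^N_1,H^N_2,\ldots$ be independent periodic band matrices of dimension $d$, with $W\gg\log d$ nonzero entries in each row that are standard Gaussians or random signs divided by $\sqrt W$. Then the following are equivalent.
\begin{enumerate}[a.]
\item $\|P_N(H^N)\|-\|P_N(s)\|\to0$ in probability for every sequence of polynomials $P_N$ of bounded degree, in a bounded number of variables, with uniformly bounded coefficients of dimension $D_N$.
\item $\log D_N=o(W^2)$.
\end{enumerate}
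\end{thm}

When the band fills the whole matrix, we obtain an answer to the question of Pisier mentioned above. The main point of this paper, however, is that the exponent $\frac14$ has nothing to do with invariance or with mean field structure. It holds under the same kind of hypothesis on the covariance as intrinsic freeness itself.

\subsection{Overview of the proofs}

\subsubsection{A Khintchine inequality}

We first prove the cruder bound $\EE\|X\|\le2\sigma(X)+o(1)$ for Gaussian matrices. Rather than counting outliers, we study a single approximate top eigenvector $\psi$, as a function of the underlying Gaussian variables. It can be chosen to be a polynomial of degree $p\approx\log(dD)$, that is, a state with at most $p$ particles in the symmetric Fock space. As in \cite{BKNPW}, the only obstruction to the desired bound is then an exchange term. We show that this term is essentially $v^2$ times a Jucys--Murphy element $J$.

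The trivial bound $J\le p$ leads to the condition $\log D\ll v^{-2}$. But the eigenvalues of $J$ are contents of boxes of Young diagrams, and a diagram with $p$ boxes has at most $\sqrt p$ rows of length greater than $\sqrt p$. We prove that a state on which $J\gg\sqrt p$ behaves like a mixture of vectors of Schmidt rank $O(\sqrt p)$, with an error that does not depend on any dimension. On the other hand, a net argument shows that vectors of Schmidt rank $o(v^{-2})$ are nearly orthogonal to all outliers, whatever the coefficients. The two facts fit together precisely when $\sqrt p\ll v^{-2}$.

\subsubsection{From Khintchine to the spectrum}

The second part of the proof shows that this crude inequality improves itself. In a suitable limiting $C^*$-algebra, the outliers generate an ideal. If $x,y$ belong to this ideal and $W$ is an independent increment of the random matrix, then $xWy$ has vanishing variance. The Khintchine inequality then gives $xWy=0$, and its constant is irrelevant. By revealing the random matrix in small increments, we deduce that an outlier can never cross a gap of the free model. As only a bound up to a constant is needed, non-Gaussian matrices can be handled by symmetrization without any loss.

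\begin{rem}
Several ingredients are taken from elsewhere. The Fock space estimate in Lemma \ref{lem:base} is that of \cite{BKNPW}. Theorem \ref{thm:df} is in the spirit of the quantum de Finetti theorems of \cite{CKMR,BH17}. Its proof uses a measurement from \cite{HHJWY}, which we analyze by purification; a related idea appears in \cite{PSTW}. The slicing of Schmidt coefficients in Lemma \ref{lem:lowrank} goes back to Connes \cite{Con76}. Section \ref{sec:spectrum} uses linearization \cite{HT05}, operator-valued subordination \cite{Voi00}, and a discrete form of the method of characteristics (cf.\ \cite{vSW19}).
\end{rem}

\subsection{Organization of this paper}

The main results are stated in Section \ref{sec:main} and illustrated in Section \ref{sec:ex}, where their optimality is proved. Section \ref{sec:prelim} contains preliminaries. The de Finetti theorem is proved in Section \ref{sec:df}, the Khintchine inequality in Section \ref{sec:khin}, and the main results in Section \ref{sec:spectrum}. Section \ref{sec:disc} discusses what remains open.

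\subsection{Notation}

We write $\|\cdot\|$ for the operator or Euclidean norm, $\|\cdot\|_\HS$ for the Hilbert--Schmidt norm, $\spc$ for the spectrum, and $\tr$, $\ntr$ for the unnormalized and normalized trace. Matrix units are denoted $e_{ij}$. For a self-adjoint operator $T$, the symbol $1(T\ge\lambda)$ denotes a spectral projection. Identity factors in tensor products are often omitted, and superscripts such as $b^{(s)}$ indicate the factor on which an operator acts.

\section{Main results}\label{sec:main}

\subsection{Concentration of the spectrum}

Fix $d\ge2$ and $v>0$. Let $H=(H_1,\ldots,H_r)$ be self-adjoint $d\times d$ random matrices, normalized so that
$$
\|\EE H_l\|\le1,\qquad \sigma(H_l)^2:=\|\EE(H_l-\EE H_l)^2\|\le1 .
$$
We consider two models.
\begin{enumerate}
\item[(G)] The entries of $H_1,\ldots,H_r$ are jointly Gaussian, and $v(H_l-\EE H_l)\le v$.
\item[(S)] $H_l=\EE H_l+\sum_{i=1}^nZ_{li}$, where the matrices $Z_{li}$ are self-adjoint and centered, the tuples $(Z_{1i},\ldots,Z_{ri})$ are independent for distinct $i$, and almost surely
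\begin{equation}\label{eq:S}
\Big\|\sum_ix_iZ_{li}\Big\|_\HS\le v\|x\|\quad\text{for all }x\in\C^n\text{ and all }l.
\end{equation}
\end{enumerate}
The matrices $H_l$ need not be independent, and some may be deterministic. In either model, choose self-adjoint $B_{li}$ so that the Gaussian tuple $(\EE H_l+\sum_ig_iB_{li})_l$ has the same covariance as $H$, and define
$$
H_{l,\fr}=\EE H_l\otimes\id+\sum_iB_{li}\otimes s_i .
$$
Note that \eqref{eq:S} implies $v(\sum_ig_iB_{li})\le v$.

Let $\mathbb P_{q,D}$ be the set of noncommutative polynomials $P=\sum_{|w|\le q}A_w\otimes x_w$ in self-adjoint variables $x_1,\ldots,x_r$, where $x_w$ ranges over the monomials of degree at most $q$ and $A_w\in\M_D(\C)$ satisfy $\|A_w\|\le1$.

\begin{thm}\label{thm:main}
For every $\varepsilon>0$ and $r,q\in\mathbb N$ there is $c>0$ with the following property. Let $H$ be as in \textup{(G)} or \textup{(S)}, and suppose that
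$$
v(\log d)^{\frac12}+v(\log D)^{\frac14}\le c .
$$
Then every self-adjoint $P\in\mathbb P_{q,D}$ satisfies
$$
\PP\big[\spc(P(H))\subseteq\spc(P(H_\fr))+[-\varepsilon,\varepsilon]\big]\ge1-e^{-c/v^2},
$$
and every $P\in\mathbb P_{q,D}$ satisfies $\PP[\|P(H)\|\le\|P(H_\fr)\|+\varepsilon]\ge1-e^{-c/v^2}$.
\end{thm}

The proof is by compactness and does not provide an explicit value of $c$.

\begin{rem}
By taking direct sums of coefficients, the conclusion extends to any fixed list of $e^{o(v^{-4})}$ polynomials simultaneously. This does not follow from a union bound, as the failure probability for one polynomial may be as large as $e^{-C/v^2}$.
\end{rem}

\subsection{Strong asymptotic freeness}

For independent isotropic matrices, the free model reduces to a free semicircular family $s=(s_1,\ldots,s_r)$.

\begin{cor}\label{cor:strong}
Fix $r,q$. For each $N$, let $H_1^N,\ldots,H_r^N$ be independent matrices as in \textup{(G)} or \textup{(S)}, with $\EE H_l^N=0$ and $\EE(H_l^N)^2=\id$. If
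\begin{equation}\label{eq:adm}
v_N^2\log d_N\to0\qquad\text{and}\qquad v_N^4\log D_N\to0,
\end{equation}
then $\|P_N(H^N)\|-\|P_N(s)\|\to0$ in probability for any $P_N\in\mathbb P_{q,D_N}$.
\end{cor}

Theorem \ref{thm:main} and Corollary \ref{cor:strong} will be proved in Section \ref{sec:spectrum}.

\section{Examples}\label{sec:ex}

\subsection{Independent entries}

Let the entries of $H_l$ on and above the diagonal be independent and centered. If they are bounded by $R$, then (S) holds with $v=\sqrt2R$, because the summands have disjoint supports. If they are real Gaussians of variance at most $R^2$, then (G) holds with the same $v$.

\begin{example}[Sparse matrices]\label{ex:sparse}
Let $\mathrm G$ be a $\Delta$-regular graph on $d$ vertices, where a loop counts once. A \emph{$\mathrm G$-Wigner matrix} is a symmetric matrix with entries $\Delta^{-1/2}\xi_{xy}1_{x\sim y}$, where $(\xi_{xy})_{x\le y}$ are independent standard Gaussians or independent random signs. Corollary \ref{cor:strong} applies to independent $\mathrm G$-Wigner matrices as soon as
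$$
\log d=o(\Delta),\qquad\log D=o(\Delta^2),
$$
whatever the graph. The same holds for the centered and normalized adjacency matrices of Erd\H os--R\'enyi graphs (with loops) of edge probability $\Delta/d\le\frac12$.
\end{example}

The exponent of $\log d$ in Theorem \ref{thm:main} cannot be improved: a Gaussian $\mathrm G$-Wigner matrix with a loop at every vertex has norm at least $\max_xH_{xx}\gtrsim\sqrt{\Delta^{-1}\log d}$ with high probability. The next result shows the same for $\log D$.

\begin{prop}\label{prop:opt}
Suppose that $\Delta\to\infty$ and that $\mathrm G$ contains a complete subgraph, with loops, on at least $\Delta/2$ vertices. For every $c>0$ there are a fixed $r$ and self-adjoint contractions $A_l$ of dimension at most $e^{c\Delta^2}$ such that independent $\mathrm G$-Wigner matrices satisfy
$$
\Big\|\sum_{l=1}^rA_l\otimes H_l\Big\|\ge4\sqrt r\ge2\Big\|\sum_{l=1}^rA_l\otimes s_l\Big\|
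$$
with probability tending to one.
\end{prop}

\begin{proof}
We adapt the construction of Pisier, cf.\ \cite[\S1.3.1]{CGvH}. Fix $0<\delta<\frac14$, and let $m=\lceil\delta\Delta\rceil$ and $r=\lceil900/\delta\rceil$. Let $M_l$ be the restriction of $\sqrt{\Delta/m}\,H_l$ to $m$ vertices of the complete subgraph. This is a Wigner matrix, so $\|M_l\|\le3$ with probability tending to one and $\ntr M_l^2\to1$ in probability.

The set of $r$-tuples of real symmetric $m\times m$ matrices of norm at most $3$ has a $\frac12$-net of cardinality at most $13^{rm^2}$. Let $A_l=\frac13\bigoplus M_l'$, where $M'$ ranges over the net. Its dimension satisfies $\log D\le C\delta\Delta^2$ for a universal constant $C$. Choose $M'$ within distance $\frac12$ of $M$ and test against the maximally entangled vector in $\C^m\otimes\C^m$. This gives
$$
\Big\|\sum_lA_l\otimes H_l\Big\|\ge\frac{\sqrt\delta}{3}\sum_l\ntr[M_l'M_l]\ge\frac{r\sqrt\delta}{7}\ge4\sqrt r
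$$
with probability tending to one. Finally, $\|\sum_lA_l\otimes s_l\|\le2\|\sum_lA_l^2\|^{1/2}\le2\sqrt r$ by \cite[\S9.9]{Pis03}.
\end{proof}

A periodic band matrix is a $\mathrm G$-Wigner matrix with $\Delta=W$ that satisfies the hypothesis of Proposition \ref{prop:opt}. Theorem \ref{thm:band} therefore follows from Corollary \ref{cor:strong} and Proposition \ref{prop:opt}, where we pad the coefficients with zeros.

\subsection{Dependent entries}

The following model is taken from \cite[\S3.2]{BBvH}.

\begin{example}[Patterned matrices]
Partition the positions of a $d\times d$ matrix into symmetric sets $S_i$, each of which meets every row at most once and has at most $\gamma d$ elements. Fill $S_i$ with copies of $\xi_i/\sqrt d$, where $\xi_i$ are independent Gaussians or signs. Then $\EE H^2=\id$ and we may take $v^2=\gamma$. Corollary \ref{cor:strong} applies to independent copies of $H$ when $\log d=o(\gamma^{-1})$ and $\log D=o(\gamma^{-2})$.
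\end{example}

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

We argue along sequences of models, and suppress the index $N$. A sequence is \emph{admissible} if $r$ is fixed and \eqref{eq:adm} holds. As $d\ge2$, this implies $v\to0$ and $v^4\log(dD)\to0$.

For a Gaussian matrix $G=\sum_ig_iB_i$ that is not self-adjoint, we define $v(G)$ by \eqref{eq:par} and set $\sigma(G)^2=\|\sum_iB_i^*B_i\|\vee\|\sum_iB_iB_i^*\|$. Both parameters are seminorms and are invariant under $G\mapsto G^*$. They are multiplied by at most $\|b\|\|b'\|$ when $G$ is replaced by $bGb'$. The norm $\|G\|$ is a $v(G)$-Lipschitz function of $g$, so it is subject to Gaussian concentration.

We use the matrix Bernstein inequality \cite{Tro15} in the following form: if $M_i$ are independent centered $d\times d$ matrices with $\|M_i\|\le R$ and $\|\sum_i\EE M_i^*M_i\|\vee\|\sum_i\EE M_iM_i^*\|\le\varsigma^2$, then
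\begin{equation}\label{eq:bern}
\Big(\EE\Big\|\sum_iM_i\Big\|^p\Big)^{1/p}\le C_p\big(\varsigma\sqrt{\log d}+R\log d\big).
\end{equation}
If $M_i$ are deterministic matrices multiplied by independent signs, this holds without the last term.

\subsection{Fock space}

Let $\mathcal F=\bigoplus_{p\ge0}\Sym^p(\C^n)$ be the $L^2$ space of the standard Gaussian measure on $\mathbb R^n$, graded by the Hermite degree, and let $\mathcal F_{\le p}$ be the subspace of polynomials of degree at most $p$. The annihilation and creation operators $a_i=\partial_i$ and $a_i^*=g_i-\partial_i$ satisfy $[a_i,a_j^*]=\delta_{ij}$. On $\Sym^p(\C^n)$ we have $a_j^*a_i=\sum_{s=1}^pe_{ji}^{(s)}$.

Given linear maps $\beta_i:V\to V'$ between finite-dimensional Hilbert spaces, let $\mathsf L=\sum_i\beta_i\otimes a_i^*$. Then
\begin{equation}\label{eq:LL}
\mathsf L^*\mathsf L=\sum_i\beta_i^*\beta_i+\mathsf K,\qquad
\mathsf K=\sum_{i,j}\beta_i^*\beta_j\otimes a_j^*a_i .
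\end{equation}
On $V\otimes\Sym^p(\C^n)$ we have $\mathsf K=\sum_{s=1}^pK^{(0,s)}$, where $K=\sum_{i,j}\beta_i^*\beta_j\otimes e_{ji}$ and the factor $V$ is labelled $0$. The following lemma identifies $K$ as a compressed transposition.

\begin{lem}\label{lem:swap}
Suppose that $\|\sum_ix_i\beta_i\|_\HS\le\kappa\|x\|$ for all $x\in\C^n$. Let $F$ exchange the two copies of $V$ in $V\otimes V\otimes V'$. There is an isometry $\iota:\C^n\to(V\otimes V')\oplus\C^n$ such that
$K=\kappa^2(\id\otimes\iota)^*(F\oplus0)(\id\otimes\iota)$.
\end{lem}

\begin{proof}
Define $Te_i=\kappa^{-1}\sum_c\beta_i^*e_c\otimes e_c$, where $(e_c)$ is an orthonormal basis of $V'$. Then $T$ is a contraction, and for $x,y\in V$
$$
\kappa^2\langle x\otimes Te_j,F(y\otimes Te_i)\rangle=\langle x,\beta_i^*\beta_jy\rangle=\langle x\otimes e_j,K(y\otimes e_i)\rangle .
$$
Take $\iota=(T,(\id-T^*T)^{1/2})$.
\end{proof}

For the model \eqref{eq:pencil} with $H_l=\sum_ig_iB_{li}$, the relevant choice is
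\begin{equation}\label{eq:row}
\beta_i=(B_{1i},\ldots,B_{ri}):\C^r\otimes\C^d\to\C^d,\qquad\mathsf A=\sum_le_l\otimes A_l,\qquad\kappa^2=rv^2 .
\end{equation}
Then $X=\mathsf{LA}+(\mathsf{LA})^*$, $\|\mathsf A\|^2\le r$, and $\mathsf A^*(\sum_i\beta_i^*\beta_i)\mathsf A=\EE X^2$.

\begin{lem}[cf.\ \cite{BKNPW}]\label{lem:base}
For the model \eqref{eq:pencil} and $p\in\mathbb N$,
$$
\EE\|X\|\le2(dD)^{1/2p}\big(\sigma(X)^2+r^2v^2p\big)^{1/2}.
$$
In particular, $\EE\|X\|\le2\sigma(X)+o(1)$ uniformly in the coefficients if $v^2\log(dD)\to0$.
\end{lem}

\begin{proof}
By \eqref{eq:LL} and Lemma \ref{lem:swap}, the restriction of $\mathsf{LA}$ to $\C^D\otimes\C^d\otimes\mathcal F_{\le p}$ has norm at most $(\sigma(X)^2+r^2v^2p)^{1/2}$, and so does that of its adjoint. Apply $X^p$ to the constant functions given by an orthonormal basis of $\C^D\otimes\C^d$ to bound $\EE\tr X^{2p}$. For the last claim take $p=\lceil\sqrt{\log(dD)}/v\rceil$.
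\end{proof}

\subsection{Representation theory}\label{sec:rep}

We recall some standard facts \cite{Ful97,GW09,Juc74}. Let $V_\mu$ be the irreducible representation of $\mathrm U(V)$ associated to a Young diagram $\mu$, and let $\mu+\Box_i$ be obtained by adding a box to row $i$.

\begin{enumerate}[1.]
\item $V^{\otimes p}=\bigoplus_{|\mu|=p}V_\mu\otimes S_\mu$, where $S_\mu$ is an irreducible representation of the symmetric group.
\item Given a representation $\varrho$ of $\mathrm U(V)$, let $J_\varrho=\sum_{x,y}e_{xy}\otimes d\varrho(e_{yx})$. This operator commutes with $\mathrm U(V)$, and it is additive under tensor products of representations. For $\varrho=V^{\otimes p}$ it is the Jucys--Murphy element $\sum_{s=1}^p(0\,s)$. On the summand $V_{\mu+\Box_i}$ of $V\otimes V_\mu=\bigoplus_iV_{\mu+\Box_i}$ it equals $\mu_i-i+1$.
\item If $V_\nu$ occurs in $V_{\mu'}\otimes V_{\mu''}$, then $\mu'\subseteq\nu$. If $\mu'$ consists of the first $k$ rows of $\mu$ and $\mu''$ of the remaining rows, then $V_\mu$ occurs in $V_{\mu'}\otimes V_{\mu''}$.
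\item If $\mu$ has at most $k$ rows, then $V_\mu$ occurs in $\Sym^{|\mu|}(V\otimes\C^k)$.
\end{enumerate}

Let $\zeta$ be an $h\times h$ matrix of i.i.d.\ standard complex Gaussians, and let $\mathsf w$ be the law of $\gamma=\zeta\zeta^*$. By the Wick formula and the identity of Jucys,
\begin{equation}\label{eq:Cn}
C_n:=\int\gamma^{\otimes n}\,\mathsf w(d\gamma)=\sum_{\pi\in S_n}h^{\#\mathrm{cycles}(\pi)}\pi
\quad\text{satisfies}\quad
C_{n+1}=C_n\Big(h+\sum_{s=1}^n(s\;\,n{+}1)\Big).
\end{equation}
The operator $C_n$ acts on $V_\mu\otimes S_\mu\subseteq(\C^h)^{\otimes n}$ as the scalar $n!\dim V_\mu/\dim S_\mu$. By Schur orthogonality, every $T$ that commutes with the permutations satisfies
\begin{equation}\label{eq:schur}
\int_{\mathrm U(h)}|{\tr}[TU^{\otimes n}]|^2\,dU=n!\tr[TC_n^{-1}T^*].
\end{equation}
The analogous formula holds for a product of two such groups.

\section{A de Finetti theorem}\label{sec:df}

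Let $\mathcal K,V$ be finite-dimensional Hilbert spaces. For an operator $R$ on $\mathcal K\otimes V$, define
$$
\|R\|_{(k)}=\sup_\Pi\|(\id\otimes\Pi)R(\id\otimes\Pi)\|,
$$
where the supremum is over projections $\Pi$ on $V$ of rank at most $k$. This quantity is unchanged if an auxiliary space is tensored onto $\mathcal K$. The aim of this section is to prove the following result, whose essential feature is that it does not involve the dimensions of $\mathcal K$ and $V$.

\begin{thm}\label{thm:df}
Let $R=\sum_{z=1}^ma_z\otimes b_z$ be a positive operator on $\mathcal K\otimes V$, with $\|a_z\|,\|b_z\|\le1$. Let $J=\sum_{s=1}^p(0\,s)$ act on $V\otimes V^{\otimes p}$, and let $Q=1(J\ge\lambda)$. If $k\in\mathbb N$ satisfies $\sqrt p\le k\le\lambda$, then
$$
\|QRQ\|\le2\|R\|_{(k)}+C_m\sqrt{k/\lambda},
$$
where $C_m$ depends only on $m$.
\end{thm}

\subsection{Bosons with $k$ colors}

For an operator $b$ on $V$, define
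$$
\Gamma(b)=\sum_{j,j'=1}^ke_{jj'}\otimes\sum_{s=1}^p(b\otimes e_{jj'})^{(s)}
\quad\text{on }\C^k\otimes(V\otimes\C^k)^{\otimes p}.
$$
The map $\Gamma$ is completely positive. The next lemma says that it behaves almost like a random completely positive map into $\M_k(\C)$.

\begin{lem}\label{lem:gard}
Let $M_1,\ldots,M_m\ge0$ be operators on $V$ that sum to $\id$, and let $t_z$ be self-adjoint contractions on $\mathcal K$. Suppose that $S=\sum_zt_z\otimes M_z$ satisfies $(\id\otimes\Pi)S(\id\otimes\Pi)\ge0$ for all projections $\Pi$ of rank at most $k$. Then for $0<\delta\le1$
$$
\sum_zt_z\otimes\Gamma(M_z)\ge-\delta\,\Gamma(\id)-\frac{Cm^2k}{\delta}
$$
on $\mathcal K\otimes\C^k\otimes\Sym^p(V\otimes\C^k)$, where $C$ is a universal constant.
\end{lem}

\begin{proof}
Fix a unit vector in this space, and write $\langle\cdot\rangle$ for the corresponding state. We split the $p$ particles into two groups, measure each group, and show that the two outcomes nearly agree.

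\emph{Step 1: the measurement.} Let $h=mk$. Apply to each particle the channel $\rho\mapsto\sum_ze_{zz}\otimes\tr_V[M_z\rho]$ from $V\otimes\C^k$ to $\C^m\otimes\C^k=\C^h$. By \eqref{eq:Cn},
$$
\mathsf M_n(d\gamma)=C_n^{-1}\gamma^{\otimes n}\,\mathsf w(d\gamma)
$$
is a positive operator-valued probability measure on $(\C^h)^{\otimes n}$, and
$$
\int\tr[c\gamma]\,\mathsf M_n(d\gamma)=h\tr c+\sum_{s=1}^nc^{(s)}\qquad\text{for all }c\in\M_h(\C).
$$
Let $\gamma_z\in\M_k(\C)$ be the transpose of the $z$th diagonal block of $\gamma$. Taking $c=e_{zz}\otimes e_{jj'}$ shows that, once the channel is taken into account,
\begin{equation}\label{eq:unbiased}
\int(\gamma_z-h)\otimes\mathsf M_n(d\gamma)
\quad\text{is the part of $\Gamma(M_z)$ due to the $n$ measured particles.}
\end{equation}
Now draw $n$ from the binomial distribution with parameters $p$ and $\frac12$. Apply $\mathsf M_n$ to the first $n$ particles and $\mathsf M_{p-n}$ to the others, and call the outcomes $\gamma$ and $\gamma'$.

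\emph{Step 2: the outcomes nearly agree.} Let $\rho$ be the density matrix of the $p$ particles after the channel. It commutes with permutations. The density of $(\gamma,\gamma')$ with respect to $\mathsf w\otimes\mathsf w$ is
\begin{equation}\label{eq:dens}
2^{-p}\sum_{n=0}^p\binom pn\tr\big[\rho\,\big(C_n^{-1}\gamma^{\otimes n}\otimes C_{p-n}^{-1}\gamma'^{\,\otimes(p-n)}\big)\big].
\end{equation}
Let $f(\zeta)=\tr[\rho^{1/2}\zeta^{\otimes p}]$, and consider the function
$$
\frac1{p!}\Big|f\Big(\frac{\zeta_1+\zeta_2}{\sqrt2}\Big)\Big|^2=\frac{2^{-p}}{p!}\bigg|\sum_{n=0}^p\binom pn\tr\big[\rho^{1/2}(\zeta_1^{\otimes n}\otimes\zeta_2^{\otimes(p-n)})\big]\bigg|^2 .
$$
Replace $\zeta_1,\zeta_2$ by $\zeta_1U_1,\zeta_2U_2$ and average over Haar unitaries. Terms with different $n$ are orthogonal, so \eqref{eq:schur} shows that the average is \eqref{eq:dens} with $\gamma=\zeta_1\zeta_1^*$ and $\gamma'=\zeta_2\zeta_2^*$. Thus $(\gamma,\gamma')$ has the law of $(\zeta_1\zeta_1^*,\zeta_2\zeta_2^*)$, where $(\zeta_1,\zeta_2)$ has the above density with respect to two independent standard complex Gaussian matrices.

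This density depends only on $\zeta_1+\zeta_2$. Hence $w=(\zeta_1-\zeta_2)/\sqrt2$ is still a standard Gaussian matrix, and $\EE\|w\|^2\lesssim h$. Let $\Delta\ge0$ be the least number such that
$$
\pm(\gamma'-\gamma)\le\delta\gamma+\Delta .
$$
As $\zeta_2\zeta_2^*-\zeta_1\zeta_1^*=2ww^*-\sqrt2(\zeta_1w^*+w\zeta_1^*)$, we have $\Delta\le(2+2/\delta)\|w\|^2$ in this realization. Therefore $\EE\Delta\lesssim h/\delta$.

\emph{Step 3: conclusion.} Condition on $(n,\gamma)$. Let $\omega$ be the conditional state of $\mathcal K\otimes\C^k$, and let $\bar\Delta$ be the conditional mean of $\Delta$. Applying \eqref{eq:unbiased} to the second group gives
$$
\EE[\gamma_z'\,|\,n,\gamma]-h=\Phi(M_z),
$$
where $\Phi$ is obtained by evaluating the second group's part of $\Gamma$ in the conditional state of that group. The map $\Phi$ is completely positive with values in $\M_k(\C)$, so its Kraus operators have rank at most $k$. By hypothesis, $\sum_zt_z\otimes\Phi(M_z)\ge0$. Step 2 gives $\pm(\gamma_z-h-\Phi(M_z))\le\delta\gamma_z+\bar\Delta$, and $t_z$ is a self-adjoint contraction. Consequently
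$$
\sum_zt_z\otimes(\gamma_z-h)\ge-\sum_z\id\otimes(\delta\gamma_z+\bar\Delta).
$$
Evaluate this inequality in the state $\omega$ and average over $(n,\gamma)$. By \eqref{eq:unbiased} and symmetry, we obtain
$$
\frac12\Big\langle\sum_zt_z\otimes\Gamma(M_z)\Big\rangle\ge-\frac\delta2\langle\Gamma(\id)\rangle-\delta mh-m\,\EE\Delta,
$$
which yields the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:df}}

We use the facts of Section \ref{sec:rep}. Both $Q$ and $R$ respect the decomposition of $V^{\otimes p}$ into irreducible representations. It therefore suffices to bound $\langle\xi,R\xi\rangle$ for a unit vector $\xi\in\mathcal K\otimes V\otimes V_\mu$ with $Q\xi=\xi$, where $|\mu|=p$.

\emph{Step 1: removing the short rows.} Let $\mu'$ consist of the first $k$ rows of $\mu$ and $\mu''$ of the others. Embed $V_\mu$ isometrically and equivariantly in $V_{\mu'}\otimes V_{\mu''}$. Then $J=J'+J''$, and $J''\le\mu_{k+1}\le p/k\le k$.

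Write $\xi=\sum_i\xi_i$ with $\xi_i\in\mathcal K\otimes V_{\mu+\Box_i}$. Only rows with $c_i:=\mu_i-i+1\ge\lambda$ occur, and these satisfy $i\le p/\lambda\le k$. The representation $V_{\mu+\Box_i}$ can occur in $V_{\mu'+\Box_j}\otimes V_{\mu''}$ only if $j=i$ or $j=k+1$. In the first case $J'=c_i$, and in the second $J'=-k$. If $\theta_i$ is the fraction of $\|\xi_i\|^2$ carried by the first case, then $c_i\le\theta_ic_i+k$. Thus $1-\theta_i\le k/\lambda$.

Since $J'$ commutes with $\mathrm U(V)$, its spectral projections keep the vectors $\xi_i$ orthogonal. Hence $\xi'=1(J'\ge\lambda)\xi$ satisfies $\|\xi-\xi'\|^2\le k/\lambda$, and
\begin{equation}\label{eq:step1}
\langle\xi,R\xi\rangle\le2\langle\xi',R\xi'\rangle+2mk/\lambda .
\end{equation}

\emph{Step 2: the long rows.} Absorb $V_{\mu''}$ into $\mathcal K$, and embed $V_{\mu'}$ in $\Sym^{|\mu'|}(V\otimes\C^k)$. Let $a_{xj}$ be the annihilation operators of the modes $e_x\otimes e_j$ of $V\otimes\C^k$, and define
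$$
\alpha=\sum_{x,j}e_{xj}\otimes a_{xj}:\ \C^k\otimes\Sym^{|\mu'|+1}(V\otimes\C^k)\to V\otimes\Sym^{|\mu'|}(V\otimes\C^k).
$$
The commutation relations give $\alpha\alpha^*=k+J'$ and $\alpha^*b\,\alpha=\Gamma(b)$. As $\alpha\alpha^*\ge\lambda$ on the spectral subspace containing $\xi'$, we can write $\xi'=\alpha u$ with $\|u\|^2\le1/\lambda$.

Since $R$ is self-adjoint, $R=\sum_z(\mathrm{Re}\,a_z\otimes\mathrm{Re}\,b_z-\mathrm{Im}\,a_z\otimes\mathrm{Im}\,b_z)$. Let $M_1,\ldots,M_{4m}$ be the operators $(\id\pm\mathrm{Re}\,b_z)/4m$ and $(\id\pm\mathrm{Im}\,b_z)/4m$. Then $S=(\|R\|_{(k)}-R)/3m$ is of the form required in Lemma \ref{lem:gard}. Evaluating the conclusion of that lemma at $u$ gives
$$
\langle\xi',R\xi'\rangle\le\|R\|_{(k)}+C_m\Big(\delta+\frac{k}{\delta\lambda}\Big).
$$
Choose $\delta=\sqrt{k/\lambda}$ and use \eqref{eq:step1}. \qed

\section{A Khintchine inequality}\label{sec:khin}

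In this section $X$ is the centered Gaussian model \eqref{eq:pencil}, with $H_l=\sum_ig_iB_{li}$. We prove the following.

\begin{thm}\label{thm:khin}
Along every admissible sequence, $\EE\|X\|\le2\sigma(X)+o(1)$.
\end{thm}

By Lemma \ref{lem:base} and Gaussian concentration, $\EE\|H_l\|\le2+o(1)$, and $\|H_l\|\le3$ with probability tending to one. In particular $\EE\|X\|=O(1)$. Moreover, the variance of $\|X\|$ is at most $r^2v^2$.

\subsection{Vectors of low rank}

\begin{lem}\label{lem:lowrank}
If $k=o(v^{-2})$, then $(\|X\|_{(k)}-2\sigma(X))_+\to0$ in probability.
\end{lem}

\begin{proof}
We must bound $|\langle\psi,X\psi\rangle|$ over unit vectors $\psi=\sum_{a\le k}\varsigma_au_a\otimes w_a$, where $(u_a)$ and $(w_a)$ are orthonormal and $\varsigma_a>0$. In these bases,
$$
\langle\psi,X\psi\rangle=\sum_l\sum_{a,b}\varsigma_a\varsigma_b(A_l)_{ab}(H_l)_{ab}.
$$
Fix $L\ge1$. Group the indices $a$ according to the position of $\log\varsigma_a$ in a randomly shifted grid of mesh $L$. This splits $\psi$ into orthogonal pieces $\psi_B$. Two indices are separated with probability at most $|\log(\varsigma_a/\varsigma_b)|/L$. Moreover, $\varsigma_a\varsigma_b|\log(\varsigma_a/\varsigma_b)|\le\frac12(\varsigma_a^2+\varsigma_b^2)$ and $\sum_b|(A_l)_{ab}(H_l)_{ab}|\le\|H_l\|$. The average of $\sum_B\langle\psi_B,X\psi_B\rangle$ over the shift thus differs from $\langle\psi,X\psi\rangle$ by at most $L^{-1}\sum_l\|H_l\|$.

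After normalization, each piece has some rank $j\le k$ and Schmidt coefficients at most $e^L/\sqrt j$. For a compression $A'=(U^*A_lU)_l$ by an isometry $U:\C^j\to\C^D$, let $M(A')$ be the supremum of $|\langle\phi,\sum_lA_l'\otimes H_l\,\phi\rangle|$ over unit vectors $\phi\in\C^j\otimes\C^d$ whose Schmidt coefficients are at most $e^L/\sqrt j$. We have shown that
$$
\|X\|_{(k)}\le\max_{j\le k}\sup_{A'}M(A')+L^{-1}\sum_l\|H_l\|.
$$

Compression does not increase $\sigma$, and $v^2\log(dk)\to0$. Lemma \ref{lem:base} therefore gives $\EE M(A')\le2\sigma(X)+o(1)$ uniformly in $j$ and $A'$. Since
$$
|\langle\phi,(A_l'\otimes B)\phi\rangle|\le e^{2L}j^{-1}\|A_l'\|_\HS\|B\|_\HS\le e^{2L}j^{-1/2}\|B\|_\HS,
$$
the function $M(A')$ is $rve^{2L}j^{-1/2}$-Lipschitz in $g$. The set of compressions of dimension $j$ has an $L^{-1}$-net in operator norm with at most $(3L)^{rj^2}$ points. The probability that $M(A')$ exceeds its mean by $1/L$ at some point of one of these nets is at most
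$$
\sum_{j\le k}(3L)^{rj^2}\exp\Big(-\frac{j}{2L^2r^2e^{4L}v^2}\Big)=o(1),
$$
as $kv^2\to0$. Thus $\|X\|_{(k)}\le2\sigma(X)+(6r+1)/L+o(1)$ with probability tending to one, and $L$ is arbitrary.
\end{proof}

If $\phi$ has Schmidt rank at most $k$, then $X\phi$ has Schmidt rank at most $rk$, so that $\|X\phi\|\le\|X\|_{((r+1)k)}\|\phi\|$. Iterating this bound yields
\begin{equation}\label{eq:power}
\|X^{2j}\|_{(k)}\le\|X\|_{((r+1)^jk)}^{2j}.
\end{equation}

\subsection{An approximate eigenvector}

Replacing $A_l$ by $A_l\oplus-A_l$, we may assume that $\|X\|$ is the largest eigenvalue of $X$. Suppose that Theorem \ref{thm:khin} fails. After passing to a subsequence, we assume for the rest of this section that
\begin{equation}\label{eq:contra}
\EE\|X\|\to\mu,\qquad\sigma(X)\to\sigma,\qquad\mu>2\sigma .
\end{equation}
We view $\M_{Dd}(\C)$, with the Hilbert--Schmidt norm, as a space $\mathcal K\otimes\C^d$ on which $X$ acts by left multiplication. Here $\mathcal K=\C^D\otimes\C^{Dd}$.

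\begin{lem}\label{lem:gibbs}
There are integers $1\le p=o(v^{-4})$ and functions $\psi_0,\psi\in\mathcal K\otimes\C^d\otimes\mathcal F$ such that $\|\psi_0(g)\|=1$ for all $g$, $\psi$ is a polynomial of degree at most $p$, and
$$
\|(X-\mu)\psi_0\|\to0,\qquad\|\psi-\psi_0\|\to0 .
$$
\end{lem}

\begin{proof}
Choose $b\to\infty$ with $b^2v^4\log(dD)\to0$. Let $\beta=b\log(dD)$, $p=\lceil b\beta\rceil$, $\omega=e^{\beta X}/\tr e^{\beta X}$ and $\psi_0=\omega^{1/2}$. The Gibbs variational principle gives $\tr[\omega(\|X\|-X)]\le1/b$. Thus $\tr[\omega(\|X\|-X)^2]\le2\|X\|/b$, and the first limit follows as $\|X\|\to\mu$ in $L^2$.

Write $X=\sum_ig_iC_i$ and $\tilde C_i=C_i-\tr[\omega C_i]$. Then $\partial_i\psi_0=\frac\beta2\int_0^1\omega^{t/2}\tilde C_i\omega^{(1-t)/2}dt$, so
$$
\|\partial_i\psi_0\|_\HS^2\le\frac{\beta^2}4\int_0^1\tr[\omega^t\tilde C_i\omega^{1-t}\tilde C_i]\,dt=\frac\beta4\,\partial_i\tr[\omega C_i].
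$$
Gaussian integration by parts yields $\sum_i\EE\|\partial_i\psi_0\|_\HS^2\le\frac\beta4\EE\|X\|$. The left-hand side is the mean Hermite degree of $\psi_0$. The projection $\psi$ of $\psi_0$ onto degree at most $p$ therefore satisfies $\|\psi-\psi_0\|^2\le\EE\|X\|/4b$.
\end{proof}

The key point is that the exchange term $\mathsf K$ is harmless on $\psi$.

\begin{lem}\label{lem:exch}
Fix $r'\in\mathbb N$ and let $V=\C^{r'}\otimes\C^d$. Let $\beta_i:V\to V'$ satisfy the assumption of Lemma \ref{lem:swap} with $\kappa^2=rv^2$, and let $\mathsf A:\C^D\to\C^{r'}\otimes\C^D$ satisfy $\|\mathsf A\|=O(1)$. Then there are polynomials $\xi\in\mathcal K\otimes V\otimes\mathcal F_{\le p}$ with
$$
\|\xi-\mathsf A\psi\|\to0,\qquad\langle\xi,\mathsf K\xi\rangle\le o(1).
$$
\end{lem}

\begin{proof}
It suffices to show that $\|1(\mathsf K\ge\varepsilon)\mathsf A\psi\|\to0$ for each $\varepsilon>0$, as we can then take $\xi=1(\mathsf K<\varepsilon_N)\mathsf A\psi$ with $\varepsilon_N\to0$ slowly. We would like to combine Theorem \ref{thm:df} with $X\psi\approx\mu\psi$, but $X$ acts on the same Fock space as $\mathsf K$. We separate the two by splitting off a small fraction $\theta\in(0,1)$ of the particles. Fix $\theta$ and $j\in\mathbb N$.

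\emph{Step 1: splitting.} With $\iota$ as in Lemma \ref{lem:swap}, consider the isometry
$$
\hat\iota x=(\sqrt{1-\theta}\,x,\sqrt\theta\,\iota x)\in\C^n\oplus\big((V\otimes V')\oplus\C^n\big),
$$
and let $\mathsf U=\bigoplus_{p'}\hat\iota^{\otimes p'}$ be the induced isometry of Fock spaces. The Fock space of a direct sum is a tensor product. Accordingly, $\mathsf U$ is the composition of the isometry
$$
\Theta\phi(g,g')=\phi(\sqrt{1-\theta}\,g+\sqrt\theta\,g')
$$
from $\mathcal F$ to $\mathcal F\otimes\mathcal F$ with an isometry that acts only on the second factor.

Let $\hat F=0\oplus F\oplus0$ and $\hat J=\sum_s\hat F^{(0,s)}$. The operator $\hat J$ acts only on $V$ and on the second Fock factor. Also $\hat\iota^*\hat F\hat\iota=\tilde K:=\theta\kappa^{-2}K$. Put $\tilde{\mathsf K}=\theta\kappa^{-2}\mathsf K$. Distinct particles are compressed separately, so on the sector with $p'\le p$ particles
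$$
(\hat J\mathsf U-\mathsf U\tilde{\mathsf K})^*(\hat J\mathsf U-\mathsf U\tilde{\mathsf K})
=\mathsf U^*\hat J^2\mathsf U-\tilde{\mathsf K}^2
=\sum_{s=1}^{p'}\big(\hat\iota^*\hat F^2\hat\iota-\tilde K^2\big)^{(0,s)}\le p .
$$
Let $\lambda=\theta\varepsilon/2\kappa^2$. The standard bound for the Sylvester equation \cite[\S VII.2]{Bha97} gives $\|1(\hat J<\lambda)\,\mathsf U\,1(\tilde{\mathsf K}\ge2\lambda)\|\le\sqrt p/\lambda=o(1)$ on these sectors. Therefore
\begin{equation}\label{eq:split}
\|1(\mathsf K\ge\varepsilon)\mathsf A\psi\|\le\|Q\mathsf A\mathsf U\psi\|+o(1),
\end{equation}
where $Q$ is the projection onto the vectors with $\hat J\ge\lambda$ that have at most $p$ particles in the second Fock factor.

\emph{Step 2: applying the de Finetti theorem.} Let $k=\lceil\sqrt p\rceil=o(v^{-2})$. By Lemma \ref{lem:lowrank}, there is an event $\Omega$ of probability $1-o(1)$ on which
$$
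\max_l\|H_l\|\le3,\qquad\|X\|\le\mu+o(1),\qquad\|X\|_{((r+1)^jr'k)}\le2\sigma+o(1).
$$
Let $y(g)=(X(g)/\mu)^j1_\Omega(g)$, acting on the first Fock factor. The function $\Theta\psi_0$ has unit norm pointwise, and it is an approximate eigenvector of $\sqrt{1-\theta}X(g)+\sqrt\theta X(g')$. Hence $\|(X(g)-\mu)\Theta\psi_0\|\le2\mu\sqrt\theta+o(1)$, which implies
\begin{equation}\label{eq:y}
\|\mathsf U\psi-y\,\mathsf U\psi\|\le2j\sqrt\theta+o(1).
\end{equation}

For fixed $g$, the operator $R=\mathsf Ay(g)^2\mathsf A^*$ on $\mathcal K\otimes V$ is a sum of elementary tensors, whose number and norms are bounded independently of $g$ and $N$. A subspace of $V$ of dimension $k$ lies in $\C^{r'}\otimes V_0$ for some $V_0$ of dimension at most $r'k$. Thus \eqref{eq:power} gives
$$
\|R\|_{(k)}\le\|\mathsf A\|^2\|y^2\|_{(r'k)}\le\|\mathsf A\|^2(2\sigma/\mu)^{2j}+o(1).
$$
On the sector with $p'\le p$ particles of type $V\otimes V'$, the operator $\hat J$ is the restriction of $\sum_{s\le p'}(0\,s)$ to an invariant subspace of $V\otimes V^{\otimes p'}$ tensored with an auxiliary space. As $k/\lambda\to0$, Theorem \ref{thm:df} yields, uniformly in $g$,
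$$
\|Q\mathsf Ay(g)\|^2=\|QRQ\|\le2\|\mathsf A\|^2(2\sigma/\mu)^{2j}+o(1).
$$
Together with \eqref{eq:split} and \eqref{eq:y}, this shows that
$$
\limsup_{N\to\infty}\|1(\mathsf K\ge\varepsilon)\mathsf A\psi\|\le C\big((2\sigma/\mu)^j+j\sqrt\theta\big)
$$
with $C$ independent of $j,\theta$. Let $\theta\to0$ and then $j\to\infty$, using \eqref{eq:contra}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:khin}}

Let $\ell_l=\sum_iB_{li}\otimes a_i^*$, so that $H_l=\ell_l+\ell_l^*$. These operators are unbounded, so some care is needed in using the above approximations. We apply Lemma \ref{lem:exch} twice. The choice \eqref{eq:row} and the identity \eqref{eq:LL} give polynomials $\xi_1,\ldots,\xi_r$ with
\begin{equation}\label{eq:xi}
\|\xi_l-A_l\psi\|\to0,\qquad\Big\|\sum_l\ell_l\xi_l\Big\|^2\le\sigma^2+o(1).
\end{equation}
Next take $r'=1$, $\mathsf A=\id$, and let $\beta_i:\C^d\to\C^r\otimes\C^d$ be the column with entries $B_{li}$. This gives a polynomial $\phi$ with $\|\phi-\psi\|\to0$ and $\sum_l\|\ell_l\phi\|^2\le r+o(1)$.

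Let $\chi=\min\{1,(4-\max_l\|H_l\|)_+\}$. This is a $v$-Lipschitz function of $g$ that equals one with probability tending to one, and $\|\chi H_l\|\le4$. The commutator $[\ell_l,\chi]=-\sum_i(\partial_i\chi)B_{li}$ has norm at most $v^2$. Hence $\|\ell_l\chi\phi\|=O(1)$, and also
$$
\|\ell_l^*\chi\phi\|\le\|H_l\chi\phi\|+\|\ell_l\chi\phi\|=O(1).
$$
As $\chi X\chi$ is uniformly bounded, Lemma \ref{lem:gibbs} gives $\langle\chi\phi,X\chi\phi\rangle\to\mu$. On the other hand, by \eqref{eq:xi},
\begin{align*}
\langle\chi\phi,X\chi\phi\rangle
&=2\,\mathrm{Re}\sum_l\langle\ell_l^*\chi\phi,A_l\chi\phi\rangle
=2\,\mathrm{Re}\sum_l\langle\ell_l^*\chi\phi,\chi\xi_l\rangle+o(1)\\
&=2\,\mathrm{Re}\Big\langle\chi\phi,\chi\sum_l\ell_l\xi_l\Big\rangle+o(1)\le2\sigma+o(1).
\end{align*}
This contradicts \eqref{eq:contra}. \qed

\section{Concentration of the spectrum}\label{sec:spectrum}

We now deduce the main results from Theorem \ref{thm:khin}. The bulk of the work lies in the following statement about linear polynomials.

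\begin{prop}\label{prop:inv}
Consider an admissible sequence of models \textup{(S)}, and let $Y=A_0\otimes\id+\sum_lA_l\otimes H_l$ with uniformly bounded self-adjoint coefficients. If $\|Y_\fr^{-1}\|\le1/\varepsilon$ for some $\varepsilon>0$ and all $N$, then there is a constant $C$ such that $\PP[\|Y^{-1}\|\le C]\to1$.
\end{prop}

Throughout its proof, $C$ denotes a constant that does not depend on $N$.

\subsection{Increments}

Write $Y=C_0+\sum_iC_i$, where $C_0=\EE Y$ and $C_i=\sum_lA_l\otimes Z_{li}$. By an \emph{interval} we mean a set $(s,t]\subseteq(0,1]$ with dyadic rational endpoints. Assign a time $t_i\in(0,1]$ to each summand in such a way that
$$
\limsup_{N\to\infty}\Big\|\sum_{t_i\in I}\EE Z_{li}^2\Big\|\le|I|\quad\text{for every interval }I\text{ and every }l.
$$
Such times exist: as $\|Z_{li}\|\le v$ and $v^2\log d\to0$, i.i.d.\ uniform times work for any finite set of intervals by \eqref{eq:bern}, and we conclude by a diagonal argument. From now on the times are fixed. Define
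$$
X(I)=\sum_{t_i\in I}C_i,\qquad\eta_I(a)=\sum_{t_i\in I}\EE[C_iaC_i].
$$
We regard $\eta_I$ as a deterministic completely positive map, which is applied pointwise to random matrices. It satisfies $\limsup\|\eta_I\|\le C|I|$. We construct the free model using separate semicircular variables for each $i$, which defines $X(I)_\fr$.

For a sequence of random matrices $x$, let
$$
\rn{x}=\sup_{p\ge1}\,\limsup_{N\to\infty}\,(\EE\|x\|^p)^{1/p}.
$$
By H\"older's inequality, this is a $C^*$-seminorm on the sequences for which it is finite. If $\rn{x}<t$, then $\PP[\|x\|\le t]\to1$. We call $x$ \emph{tame} if $x=\sum_{j\le m}a_j\otimes b_j$, where $m$ is fixed, the $a_j\in\M_D(\C)$ are deterministic and uniformly bounded, and the $b_j\in\M_d(\C)$ are random with $\sup_N\EE\|b_j\|^p<\infty$ for all $p$.

\begin{lem}\label{lem:inputs}
Let $I_1,\ldots,I_L$ be disjoint subintervals of an interval $I$. Let $a,x,y,x_j,y_j$ be tame, and jointly independent of the summands with $t_i\in I$.
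\begin{enumerate}[a.]
\item $\rn{\sum_{t_i\in I}C_iaC_i-\eta_I(a)}=0$.
\item $\rn{\sum_jx_jX(I_j)y_j}^2\le C\sum_j\big(\rn{x_j}^2\rn{\eta_{I_j}(y_jy_j^*)}+\rn{y_j}^2\rn{\eta_{I_j}(x_j^*x_j)}\big)$.
\item $\rn{\eta_{I'}(xX(I)y)}=0$ for every interval $I'$.
\item If the $I_j$ have equal length and partition $I$, then
$$
\Big\|\sum_jX(I_j)aX(I_j)-\eta_I(a)\Big\|_{\mathrm r}\le C\rn{a}L^{-1/2}.
$$
\end{enumerate}
The constant $C$ does not depend on the intervals, on $L$, or on the tame sequences. Moreover, $X(I)$ is tame and $\rn{X(I)}\le C|I|^{1/2}$.
\end{lem}

\begin{proof}
We argue conditionally on the tame sequences.

\emph{Part a.} By tameness, it suffices to consider $\sum_i(Z_{li}bZ_{l'i}-\EE[Z_{li}bZ_{l'i}])$ for a $d\times d$ matrix $b$. This sum satisfies \eqref{eq:bern} with $R=2v^2\|b\|$ and $\varsigma=v\|b\|$.

\emph{Part b.} Theorem \ref{thm:khin} holds along all admissible sequences, so it has the following uniform version. For fixed $m,p$ there are $\varepsilon_N\to0$ such that
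\begin{equation}\label{eq:unif}
(\EE\|T\|^p)^{1/p}\le2\sigma(T)+\varepsilon_N\Lambda
\end{equation}
for every $T=\sum_{j\le m}a_j\otimes G_j$ with $\|a_j\|\le1$ and centered jointly Gaussian $G_j$ such that $\sigma(G_j)\le\Lambda$ and $v(G_j)\le\Lambda v$. To reduce to the self-adjoint case, split $G_j$ into real and imaginary parts and replace $T$ by its self-adjoint dilation. The passage to $p$th moments is by Gaussian concentration.

By symmetrization, the $L^p$ norm of the sum in part b is at most $\sqrt{2\pi}$ times that of $T=\sum_j\sum_{t_i\in I_j}g_ix_jC_iy_j$, where $g_i$ are independent standard Gaussians. Condition on everything but $g$. Then \eqref{eq:unif} applies, with matrices $G$ of the form $b(\sum_ig_iZ_{li})b'$. By \eqref{eq:S}, we may take for $\Lambda$ a constant times the maximum of $\|b\|\|b'\|(1+\|\sum_iZ_{li}^2\|^{1/2})$, which has bounded moments by \eqref{eq:bern}. Finally,
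$$
\sigma(T)^2\le\sum_j\Big(\|x_j\|^2\Big\|\sum_{t_i\in I_j}C_iy_jy_j^*C_i\Big\|+\|y_j\|^2\Big\|\sum_{t_i\in I_j}C_ix_j^*x_jC_i\Big\|\Big),
$$
and we conclude by part a. The same argument applied to $\sum_{t_i\in I}Z_{li}$ proves the last assertion of the lemma.

\emph{Part c.} By tameness it suffices to consider $\sum_{t_i\in I}\Phi(bZ_{li}b')$, where $\Phi(c)=\sum_\alpha B_\alpha cB_\alpha'$, and where $\sum_\alpha g_\alpha B_\alpha$ and $\sum_\alpha g_\alpha B_\alpha'$ are self-adjoint Gaussian matrices with $\sigma\le1$ and covariance parameter at most $v$. For a unit vector $u$, we use \eqref{eq:S} and then the covariance bound to obtain
\begin{align*}
\sum_i\|\Phi(bZ_{li}b')u\|^2&\le v^2\sum_{z,z'}\|\Phi(be_{zz'}b')u\|^2
=v^2\sum_{z'}\Big\|\sum_\alpha\langle e_{z'},b'B_\alpha'u\rangle B_\alpha b\Big\|_\HS^2\\
&\le v^4\|b\|^2\sum_\alpha\|b'B_\alpha'u\|^2\le v^4\|b\|^2\|b'\|^2 .
\end{align*}
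The same holds for the adjoints. By symmetrization and \eqref{eq:bern} for random signs, the $L^p$ norm of the sum is at most $C_pv^2\sqrt{\log d}\,\|b\|\|b'\|$.

\emph{Part d.} The diagonal terms $C_iaC_i$ are handled by part a. The sum of the remaining terms $C_iaC_{i'}$ is four times the average, over a uniformly random set $S$, of the sum restricted to $i\in S$ and $i'\notin S$. The restricted sum has the law of a conditional expectation of $\sum_jX(I_j)aX'(I_j)$, where $X'$ is an independent copy of $X$. Apply part b with $x_j=\id$ and $y_j=aX'(I_j)$. Each of the $L$ terms on the right-hand side is at most $C\rn a^2L^{-2}$.
\end{proof}

\subsection{The ideal of outliers}

Let $\mathcal D$ be the $*$-algebra of deterministic tame sequences. It is invariant under each $\eta_I$. Let $\mathcal P$ be the $*$-algebra of polynomials in the increments $X(I)$ with coefficients in $\mathcal D$. Each $a\in\mathcal P$ defines a tame random sequence, again denoted $a$, and a sequence $a_\fr$ in the free model. We equip $\mathcal P$ with the $C^*$-seminorm
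$$
\|a\|=\max\big\{\rn a,\ \limsup_{N\to\infty}\|a_\fr\|\big\},
$$
and let $\mathcal A$ be the separated completion. The free Khintchine inequality \cite[\S9.9]{Pis03} and Lemma \ref{lem:inputs} give $\|X(I)\|\le C|I|^{1/2}$.

The map $a\mapsto a_\fr$ extends to a $*$-homomorphism $\pi$ from $\mathcal A$ into the algebra of bounded sequences modulo null sequences. It is isometric on the closure $\bar{\mathcal D}$ of $\mathcal D$. The elements of $\ker\pi$ should be thought of as outliers. For $S\subseteq(0,1]$, let $\mathcal P_S$ be generated by $\mathcal D$ and the increments $X(I)$ with $I\subseteq S$, and let $\mathcal A_S$ be its closure.

Let $\mathcal Ea=(\mathrm{id}\otimes\tau)(a_\fr)$, where $\tau$ is the trace of the semicircular family. The formula for semicircular moments in terms of noncrossing pairings \cite{NS06} shows that $\mathcal E$ maps $\mathcal P$ to $\mathcal D$, and that for $x,a,y\in\mathcal P_{I^c}$
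\begin{equation}\label{eq:nc}
\mathcal E[xX(I)y]=0,\qquad\mathcal E[xX(I)aX(I)y]=\mathcal E[x\,\eta_I(\mathcal Ea)\,y].
\end{equation}
As $\|\mathcal Ea\|\le\|\pi(a)\|$, it extends to a map $\mathcal A\to\bar{\mathcal D}$ that factors through $\pi$.

\begin{lem}\label{lem:weak}
$\rn{\eta_{I'}(a)-\eta_{I'}(\mathcal Ea)}=0$ for every $a\in\mathcal P$ and every interval $I'$.
\end{lem}

\begin{proof}
We use induction on the degree $q$ of a monomial $a$, the case $q=0$ being trivial. Write $x\equiv y$ if $\rn{x-y}=0$.

Suppose first that $a=xX(I)y$ with $x,y\in\mathcal P_{I^c}$. Then the claim follows from Lemma \ref{lem:inputs}c and \eqref{eq:nc}.

Suppose next that $a=xX(I)a'X(I)y$ with monomials $x,a',y\in\mathcal P_{I^c}$. Divide $I$ into $L$ equal intervals $I_j$. By Lemma \ref{lem:inputs}c, the terms $X(I_j)a'X(I_{j'})$ with $j\ne j'$ do not contribute to $\eta_{I'}(a)$. Letting $L\to\infty$ in Lemma \ref{lem:inputs}d, and then using the induction hypothesis twice, we obtain
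$$
\eta_{I'}(a)\equiv\eta_{I'}(x\eta_I(a')y)\equiv\eta_{I'}(x\eta_I(\mathcal Ea')y)\equiv\eta_{I'}(\mathcal E[x\eta_I(\mathcal Ea')y]).
$$
The last expression is $\eta_{I'}(\mathcal Ea)$ by \eqref{eq:nc}.

In general, expand $a$ by dividing all its intervals into cells of a grid of mesh $1/L$. The above cases cover each term in which some cell appears exactly once or twice. There are $O(L^{q/3})$ other terms, each of norm $O(L^{-q/2})$. Let $L\to\infty$.
\end{proof}

The following identities explain why the constant in the Khintchine inequality does not matter.

\begin{lem}\label{lem:key}
If $x,y\in\mathcal A_{I^c}\cap\ker\pi$ and $a\in\mathcal A_{I^c}$, then
$$
xX(I)y=0,\qquad xX(I)aX(I)y=x\,\eta_I(\mathcal Ea)\,y .
$$
\end{lem}

\begin{proof}
For $y\in\mathcal P$, Lemma \ref{lem:weak} gives $\rn{\eta_I(yy^*)}\le C\|\pi(y)\|^2$. Lemma \ref{lem:inputs}b therefore implies
$$
\|xX(I)y\|\le C\big(\|x\|\|\pi(y)\|+\|\pi(x)\|\|y\|\big)
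$$
for $x,y\in\mathcal P_{I^c}$. This extends to $\mathcal A_{I^c}$ by continuity, and proves the first identity.

For the second, divide $I$ into $L$ equal intervals. If $j\ne j'$, then $aX(I_{j'})y$ lies in $\mathcal A_{I_j^c}\cap\ker\pi$, so $xX(I_j)aX(I_{j'})y=0$ by the first identity. The seminorm $\rn\cdot$ extends continuously to $\mathcal A$ and agrees with the norm on $\ker\pi$. Lemmas \ref{lem:inputs}d and \ref{lem:weak} now show that the difference between the two sides has norm at most $C\|x\|\|a\|\|y\|L^{-1/2}$. Let $L\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:inv}}

By assumption $\pi(Y)$ is invertible, and its inverse lies in the $C^*$-algebra $\pi(\mathcal A)$. Let $G=\mathcal E[\pi(Y)^{-1}]\in\bar{\mathcal D}$, and define for dyadic $t\in[0,1]$
$$
Y_t=C_0+X((0,t])-\eta_{(t,1]}(G)\in\mathcal A_{(0,t]}.
$$
Then $Y_1=Y$. We first recall the subordination property of the free model.

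\begin{lem}\label{lem:sub}
$\pi(Y_t)$ is invertible, $\|\pi(Y_t)^{-1}\|\le1/\varepsilon$, and $\mathcal E[\pi(Y_t)^{-1}]=G$.
\end{lem}

\begin{proof}
We work in the free model for fixed $N$, and drop the subscript. Let $\mathcal E_t$ be the conditional expectation onto the matrices over the von Neumann algebra generated by the semicircular variables with times $t_i\le t$. In any noncrossing pairing, a later variable must be paired with another copy of itself. Thus
$$
\mathcal E_t[X((t,1])Y^m]=\sum_{j=0}^{m-1}\eta_{(t,1]}(\mathcal E[Y^j])\,\mathcal E_t[Y^{m-1-j}].
$$
Summing a geometric series, we find that $R(z)=(Y-z)^{-1}$ satisfies
$$
\big(C_0+X((0,t])-z-\eta_{(t,1]}(\mathcal E[R(z)])\big)\,\mathcal E_t[R(z)]=\id
$$
for large $|z|$. The identity extends analytically to the connected set $\C\setminus\spc(Y)$, which contains $0$. At $z=0$ both factors are self-adjoint, so $Y_t^{-1}=\mathcal E_t[Y^{-1}]$.
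\end{proof}

We now show that every $Y_t$ is invertible in $\mathcal A$. This holds for $t=0$, because $\pi$ is isometric on $\bar{\mathcal D}$. Choose a dyadic $\delta>0$ such that $\|X(I)\|+\|\eta_I(G)\|\le\varepsilon/2$ whenever $|I|\le\delta$. It suffices to show that if $Y_t$ is invertible, then so is $Y_s$ for dyadic $t\le s\le(t+\delta)\wedge1$.

Let $f(x)=\mathrm{sign}(x)\max\{|x|,\varepsilon\}$, which is continuous on $\spc(Y_t)$, and let $y=f(Y_t)-Y_t$. By Lemma \ref{lem:sub}, $\pi(y)=0$. Using the functional calculus, factor $y=y_1y_2$ with $y_1,y_2\in\mathcal A_{(0,t]}\cap\ker\pi$. As $\|(Y_t+y)^{-1}\|\le1/\varepsilon$, the choice of $\delta$ ensures that
$$
R_s=(Y_s+y)^{-1}\in\mathcal A_{(0,s]}
$$
exists and has norm at most $2/\varepsilon$. Moreover $\pi(R_s)=\pi(Y_s)^{-1}$, so $\mathcal ER_s=G$. Since $Y_sR_s=\id-y_1y_2R_s$, the element $Y_s$ is invertible if and only if $\id-y_2R_sy_1$ is.

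We claim that $y_2R_sy_1$ does not depend on $s$. For $I=(s,s']$ we have $Y_{s'}-Y_s=X(I)+\eta_I(G)$, and therefore
$$
R_{s'}-R_s=-R_sX(I)R_s+R_s\big(X(I)R_sX(I)-\eta_I(G)\big)R_s+O(|I|^{3/2}).
$$
Both $y_2R_s$ and $R_sy_1$ belong to $\mathcal A_{I^c}\cap\ker\pi$. Lemma \ref{lem:key} gives $\|y_2(R_{s'}-R_s)y_1\|=O(|I|^{3/2})$, and the claim follows by summing over fine partitions. Hence $Y_s$ is invertible.

We have shown that $Y$ is invertible in $\mathcal A$. There is thus $a\in\mathcal P$ with $\rn{aY-\id}<\frac12$. With probability tending to one, $\|aY-\id\|\le\frac12$ and $\|a\|\le C$, and then $\|Y^{-1}\|\le2C$. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We first prove the spectral inclusion for the model (S), with probability at least $\frac12$. If no $c$ works, there is an admissible sequence of counterexamples. After passing to a subsequence, $\spc(P(H_\fr))$ converges in the Hausdorff metric to a compact set $\Sigma$.

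Fix a real $\lambda\notin\Sigma$. By repeated use of the identity
$$
\begin{bmatrix}\id&b\\0&\id\end{bmatrix}
\begin{bmatrix}a+bb'&0\\0&\id\end{bmatrix}
\begin{bmatrix}\id&0\\-b'&\id\end{bmatrix}
=\begin{bmatrix}a&b\\-b'&\id\end{bmatrix},
$$
we can write $U((\lambda-P)\oplus\id)U'=L$. Here $L$ has degree one, $U^{\pm1}$ and $U'^{\pm1}$ are polynomials of bounded degree, and all coefficients are uniformly bounded and have dimension $O(D)$. The inverse of $L(H_\fr)$ is uniformly bounded for large $N$. Apply Proposition \ref{prop:inv} to the self-adjoint dilation of $L$, and recall that $\|H_l\|\le C$ with probability tending to one. We obtain a constant $C_\lambda$ with $\PP[\|(\lambda-P(H))^{-1}\|\le C_\lambda]\to1$.

Thus each $\lambda\notin\Sigma$ has a neighborhood that is disjoint from $\spc(P(H))$ with probability tending to one. As $\|P(H)\|\le C$ with probability tending to one, compactness gives $\PP[\spc(P(H))\subseteq\Sigma+[-\frac\varepsilon2,\frac\varepsilon2]]\to1$. This is a contradiction.

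To improve the probability, apply this result to the direct sum of $M=\lceil e^{c/v^2}\rceil$ independent copies of $H$. This changes neither $v$ nor the spectrum of the free model, and $v^2\log(dM)$ is as small as we wish if $c$ is small enough. If one copy fails with probability $\varrho$, then $(1-\varrho)^M\ge\frac12$, so $\varrho\le e^{-c/v^2}$.

For the model (G), replace each $g_i$ by a normalized sum of $m$ independent signs. This yields a model (S) with the same $v$ and the same free model. As the spectral inclusion is a closed condition, we may let $m\to\infty$. Finally, the norm bound follows by applying the spectral inclusion to the self-adjoint dilation of $P$. \qed

\subsection{Proof of Corollary \ref{cor:strong}}

By independence and $\EE H_l^2=\id$, the operators $H_{l,\fr}$ have the joint moments of a free semicircular family with respect to the faithful trace $\ntr\otimes\tau$; see \cite[\S7.2]{BBvH}. Thus $\|P_N(H_\fr)\|=\|P_N(s)\|$, and Theorem \ref{thm:main} gives the upper bound.

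The lower bound follows by a standard argument. Adding an independent copy of $H_1$ if needed, we assume that $r\ge2$. Then $C^*(s)$ is simple \cite{Dyk99}. It is also exact, being a subalgebra of the nuclear Cuntz--Toeplitz algebra. By exactness \cite[Chapter 17]{Pis03}, for each $\varepsilon>0$ the span of the monomials of degree at most $q$ embeds in some $\M_m(\C)$ with completely bounded distortion at most $1+\varepsilon$. The norm of an element of $\M_D(\C)\otimes\M_m(\C)$ is attained on a subspace of $\C^D$ of dimension at most $2m$. We can therefore compress the coefficients of $P_N$ to dimension at most $2m$, obtaining $P_N'$ with
$$
\|P_N(s)\|\le(1+\varepsilon)\|P_N'(s)\|,\qquad\|P_N'(H)\|\le\|P_N(H)\|.
$$

Every subsequence has a further subsequence along which $P_N'$ converges to some $P'$, and along which the upper bound holds almost surely for all scalar polynomials. For each such outcome, and along any further subsequence, $s_l\mapsto(H_l^N)_N$ extends to a unital $*$-homomorphism into the bounded sequences modulo null sequences. By simplicity it is injective, hence completely isometric. Thus $\liminf\|P'(H^N)\|\ge\|P'(s)\|$. As $\varepsilon$ is arbitrary, the proof is complete. \qed

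\section{Discussion and further questions}\label{sec:disc}

\subsection{Quantitative bounds}

Theorem \ref{thm:main} identifies the optimal regime, but gives no rate. Proposition \ref{prop:opt} shows that the constant $c$ must depend on the number $r$ of random matrices. It would be interesting to prove an inequality whose error is a power of $v(\log d)^{1/2}+v(\log D)^{1/4}$. Our argument applies Theorem \ref{thm:df} to high powers of $X$, for which the number of elementary tensors grows exponentially, so a new idea appears to be needed.

\subsection{The threshold for individual models}

The condition $\log D=o(v^{-4})$ is the best possible in terms of $v$, and it is the exact threshold for band matrices. We do not claim that it is the exact threshold for every model. The counterexample in Proposition \ref{prop:opt} stores a dense submatrix with order $\Delta^2$ entries. If $\mathrm G$ is a sparse expander, no such submatrix exists, and one may expect the threshold to be of the order of the number of edges.

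A natural candidate for the general answer is the least dimension of a subspace of the Gaussian variables for which $\|\sum_iB_i\otimes\bar B_i\|$, summed over an orthonormal basis of that subspace, is not small. Proving this would require a version of Theorem \ref{thm:df} in which the number of long rows may exceed their length. We leave this question open.

\begin{thebibliography}{99}

\bibitem{BBvH} A.~S. Bandeira, M.~T. Boedihardjo, and R.~van Handel. Matrix concentration inequalities and free probability. \emph{Invent. Math.}, 234:419--487, 2023.

\bibitem{BKNPW} A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti, and R.~Wang. Matrix concentration and equivalent operators on Fock spaces. arXiv:2610.01982, 2026.

\bibitem{BC22} S.~Belinschi and M.~Capitaine. Strong convergence of tensor products of independent G.U.E. matrices. arXiv:2205.07695, 2022.

\bibitem{Bha97} R.~Bhatia. \emph{Matrix Analysis}. Springer, 1997.

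\bibitem{BC23} C.~Bordenave and B.~Collins. Norm of matrix-valued polynomials in random unitaries and permutations. Preprint, 2023.

\bibitem{BvH24} T.~Brailovskaya and R.~van Handel. Universality and sharp matrix concentration inequalities. \emph{Geom. Funct. Anal.}, 34, 2024.

\bibitem{BH17} F.~G.~S.~L. Brand\~ao and A.~W. Harrow. Quantum de Finetti theorems under local measurements with applications. \emph{Comm. Math. Phys.}, 353, 2017.

\bibitem{CGvH} C.-F. Chen, J.~Garza-Vargas, and R.~van Handel. A new approach to strong convergence II. The classical ensembles. arXiv:2412.00593, 2024.

\bibitem{CKMR} M.~Christandl, R.~K\"onig, G.~Mitchison, and R.~Renner. One-and-a-half quantum de Finetti theorems. \emph{Comm. Math. Phys.}, 273, 2007.

\bibitem{CGP22} B.~Collins, A.~Guionnet, and F.~Parraud. On the operator norm of non-commutative polynomials in deterministic matrices and iid GUE matrices. \emph{Camb. J. Math.}, 10, 2022.

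\bibitem{Con76} A.~Connes. Classification of injective factors. \emph{Ann. of Math.}, 104:73--115, 1976.

\bibitem{Dyk99} K.~J. Dykema. Simplicity and the stable rank of some free product $C^*$-algebras. \emph{Trans. Amer. Math. Soc.}, 351:1--40, 1999.

\bibitem{Ful97} W.~Fulton. \emph{Young Tableaux}. Cambridge University Press, 1997.

\bibitem{GW09} R.~Goodman and N.~R. Wallach. \emph{Symmetry, Representations, and Invariants}. Springer, 2009.

\bibitem{HT05} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a group. \emph{Ann. of Math.}, 162:711--775, 2005.

\bibitem{HHJWY} J.~Haah, A.~W. Harrow, Z.~Ji, X.~Wu, and N.~Yu. Sample-optimal tomography of quantum states. \emph{IEEE Trans. Inform. Theory}, 63:5628--5641, 2017.

\bibitem{Hay22} B.~Hayes. A random matrix approach to the Peterson--Thom conjecture. \emph{Indiana Univ. Math. J.}, 71, 2022.

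\bibitem{Juc74} A.-A.~A. Jucys. Symmetric polynomials and the center of the symmetric group ring. \emph{Rep. Math. Phys.}, 5:107--112, 1974.

\bibitem{MdlS} M.~Magee and M.~de la Salle. Strong asymptotic freeness of Haar unitaries in quasi-exponential dimensional representations. arXiv:2409.03626, 2024.

\bibitem{NS06} A.~Nica and R.~Speicher. \emph{Lectures on the Combinatorics of Free Probability}. Cambridge University Press, 2006.

\bibitem{Par24} F.~Parraud. The spectrum of a tensor of random and deterministic matrices. Preprint, 2024.

\bibitem{PSTW} A.~Pelecanos, J.~Spilecki, E.~Tang, and J.~Wright. Mixed state tomography reduces to pure state tomography. Preprint, 2025.

\bibitem{Pis03} G.~Pisier. \emph{Introduction to Operator Space Theory}. Cambridge University Press, 2003.

\bibitem{Pis14} G.~Pisier. Random matrices and subexponential operator spaces. \emph{Israel J. Math.}, 203:223--273, 2014.

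\bibitem{Tro15} J.~A. Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.}, 8:1--230, 2015.

\bibitem{Voi00} D.~Voiculescu. The coalgebra of the free difference quotient and free probability. \emph{Int. Math. Res. Not.}, 2000.

\bibitem{vSW19} P.~von Soosten and S.~Warzel. Random characteristics for Wigner matrices. \emph{Electron. Commun. Probab.}, 24, 2019.

\end{thebibliography}

\end{document}
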